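\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\by}{\mathbf y}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\nm}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Second Main Theorem outside a small locus]{A Second Main Theorem for All Hypersurfaces Outside a Locus of Nearly Minimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nevanlinna theory, Second Main Theorem, Green--Griffiths conjecture, Lang's conjecture, multiplier ideals, Wronskians}

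\begin{abstract}
Hypersurfaces $D\subset\PP^n$ of degree $d$ depend on about $d^n/n!$ parameters. We prove that outside an algebraic subset of dimension $d^{\,n-1+o(1)}$, every algebraically nondegenerate entire curve satisfies
\[
T_f(r)\leqslant N_f^{[1]}(r,D)\quad\parallel,
\]
and no reduced irreducible $D$ contains a Zariski dense entire curve. The exponent $n-1$ is optimal, because rational hypersurfaces already depend on that many parameters.

More generally, for $m<n$ the hypersurfaces that contain or omit an entire curve with Zariski closure of dimension at least $m$ have codimension asymptotic to $d^m/m!$. We also prove an asymptotically sharp defect relation in every codimension. Combined with recent work on surfaces, these results give Lang's hyperbolicity conjecture outside codimension about $d^3/6$.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Motivation}
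The Green--Griffiths conjecture \cite{GG} predicts that a variety of general type, or of log general type, contains no Zariski dense entire curve. Its quantitative form for a hypersurface $D\subset\PP^n$ is a Second Main Theorem. This is an upper bound for the order function of $f\colon\C\to\PP^n$ by a truncated counting function, where
\[
T_f(r)=\int_1^r\frac{du}{u}\int_{|\zeta|<u}f^*\omega_{\rm FS},\qquad
N_f^{[k]}(r,D)=\int_1^r\sum_{|\zeta|<u}\min\{k,\ord_\zeta f^*D\}\,\frac{du}{u}.
\]
The symbol $\parallel$ marks inequalities that may fail on a set of radii of finite length.

Hou, Huynh, Merker and Xie \cite{HHMX} proved such a theorem for three generic conics in $\PP^2$, with truncation level one and constant $5$. Dimension two has since been settled. Guo, Hou and Xie proved the Green--Griffiths--Lang conjecture for surfaces \cite{GHX2}, using OpenAI's work on Vojta's conjecture, and then the sharp Second Main Theorem on surfaces \cite{GHX3}.

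In higher dimension the conjecture is open, even for smooth hypersurfaces of very large degree. For a \emph{general} hypersurface of large degree one knows algebraic degeneracy \cite{DMR,Da}, hyperbolicity \cite{Siu,Br,BK}, and Second Main Theorems \cite{Siu,HVX,BD}. These results exclude a proper algebraic subset of the parameter space, which could a priori be a divisor. The strongest bound we know on the size of the exceptional set is in \cite{GHX1}. There, in large dimension and in the optimal range of degrees, the nonhyperbolic hypersurfaces are shown to have real Hausdorff codimension $2(d-2n+3)$. This is linear in $d$, whereas the parameter space has dimension of order $d^n$.

We ask how special a hypersurface must be in order to contain, omit, or rarely meet an entire curve with a given Zariski closure. For large $d$ we answer this up to terms of lower order. The answer resembles the explicit Noether--Lefschetz theorems \cite{Gr,Ot}: the number of conditions imposed by an entire curve is governed by the Hilbert function of its Zariski closure.

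\subsection{Our Main Result}
Fix $n\geqslant2$. Let $S_d$ be the space of forms of degree $d$ on $\PP^n$, and let $\mathbf P_d$ be the projective space of their divisors. These divisors may be singular, reducible or nonreduced. For $V\subset\PP^n$, put $h_V(e)=\dim S_e/I(V)_e$. Entire curves are always nonconstant.

\begin{thm}\label{A}
Let $0<\eta<1$ and $d\geqslant d_0(n,\eta)$. There are closed algebraic subsets $\Sigma_1\supset\Sigma_2\supset\cdots$ of $\mathbf P_d$, with $\codim\Sigma_c\geqslant c$, that have the following property. Let $D\notin\Sigma_c$, and let $f\colon\C\to\PP^n$ be an entire curve with Zariski closure $V$. If $h_V(e)\geqslant c$ for an integer $0\leqslant e\leqslant d-d^\eta$, then $f(\C)\not\subset D$ and
\[
T_f(r)\leqslant\frac{d^{\eta}}{d-e}\,N_f^{[1]}(r,D)\quad\parallel.
\]
\end{thm}

\subsection{Consequences}
In this subsection $\eta$ is fixed and $d$ is large.

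\begin{cor}\label{GGcor}
There is a closed algebraic subset $\Sigma\subset\mathbf P_d$ of dimension $O(d^{\,n-1+\eta})$ such that, for $D\notin\Sigma$:
\begin{enumerate}
\item every algebraically nondegenerate entire curve satisfies $T_f(r)\leqslant N_f^{[1]}(r,D)\ \parallel$;
\item every entire curve in $D$ or in $\PP^n\setminus D$ lies in a hypersurface of degree less than $d$.
\end{enumerate}
In particular, $\PP^n\setminus D$ has no Zariski dense entire curve, and neither has $D$ if it is reduced and irreducible.
\end{cor}

\begin{proof}
Take $e=\lfloor d-d^\eta\rfloor$ and $c=\binom{e+n}{n}$. Then $\dim\Sigma_c\leqslant\binom{d+n}{n}-c=O(d^{\,n-1+\eta})$. Moreover $h_V(e)=c$ unless $V$ lies in a hypersurface of degree $e$.
\end{proof}

The exponent $n-1$ cannot be lowered, in either the compact or the logarithmic case. Let $G_j$ be a general form of degree $j$ in $X_0,\dots,X_{n-1}$. The hypersurface $X_nG_{d-1}+G_d=0$ is rational. The complement of $X_0(X_nX_0^{d-2}-G_{d-1})=0$ is $\C^{n-1}\times\C^*$. Both families have dimension of order $d^{\,n-1}$.

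Corollary~\ref{GGcor} applies to the general member of \emph{every} irreducible family of dimension greater than $\dim\Sigma$. Examples are the hypersurfaces defined by invariants of a fixed finite linear group, for $d$ divisible by its order. Other examples are the perturbations of an arbitrary affine equation of degree $d$ by polynomials of degree at most $d^{1-1/n+\eta}$, for $\eta<1/n$.

\begin{cor}\label{NL}
For $1\leqslant m<n$, let $\mathcal N_m\subset\mathbf P_d$ be the Zariski closure of the set of $D$ such that $D$ or $\PP^n\setminus D$ contains an entire curve with Zariski closure of dimension at least $m$. Then
\[
\codim\mathcal N_m=\frac{d^m}{m!}+O(d^{\,m-1+\eta}).
\]
Moreover, outside a closed algebraic subset of codimension at least $2d-O(d^\eta)$, every entire curve in $D$ or in $\PP^n\setminus D$ lies in a line.
\end{cor}

\begin{proof}
Keep $e=\lfloor d-d^\eta\rfloor$. One has $h_V(e)\geqslant\binom{e+m}{m}$ if $\dim V\geqslant m$, and $h_V(e)\geqslant2e+1$ if $V$ is not a line. Theorem~\ref{A} gives the two lower bounds. Containing a fixed $m$-plane imposes $\binom{d+m}{m}$ conditions, which gives the upper bound.
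\end{proof}

For large $d$, the hypersurfaces containing a line thus form the unique largest component of the \emph{Zariski closure} of the nonhyperbolic locus. The case $m=3$ bears on Lang's conjecture \cite{La} that a projective variety is hyperbolic when all its subvarieties are of general type.

\begin{cor}\label{Lang}
Let $n\geqslant4$ and $D\notin\mathcal N_3$, a subset of codimension $(1+o(1))\,d^3/6$. Then $D$ is Kobayashi hyperbolic if and only if all irreducible curves and surfaces in $D$ are of general type.
\end{cor}

\begin{proof}
If $D$ is not hyperbolic, Brody's theorem gives an entire curve in $D$. Its Zariski closure $V$ is a curve or a surface, and the entire curve lifts to a resolution of $V$. A curve of general type has no entire curve. On a smooth projective surface of general type, every entire curve lies in a rational or elliptic curve \cite[Theorem 1.1]{GHX2}. So $V$ is not of general type. Conversely, a curve or surface that is not of general type has an entire curve through a general point, by the classification of surfaces and \cite{MM}.
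\end{proof}

This is the only place where a recent preprint is used as an input.

\subsection{Our Second Result: A Sharp Defect Relation}
Raising the truncation level gives the correct coefficient.

\begin{thm}\label{B}
Let $k>n$, $\varepsilon>0$ and $d\geqslant d_0(n,k,\varepsilon)$. There are closed algebraic subsets $\Sigma_c\subset\mathbf P_d$, with $\codim\Sigma_c\geqslant c$, that have the following property. Let $D\notin\Sigma_c$, and let $f$ be an entire curve with Zariski closure $V\not\subset D$. If $h_V(e)\geqslant c$ for an integer $e\geqslant0$, then
\[
\Big(d-\frac{k}{k-n}\,e-\varepsilon d\Big)\,T_f(r)\leqslant N_f^{[k]}(r,D)\quad\parallel.
\]
\end{thm}

\begin{rmk}
For large $k$ and small $\varepsilon$ the coefficient approaches $d-e$, which is optimal. Let $V=\PP^m$, $1\leqslant e\leqslant d$ and $c=h_V(e)$. Requiring multiplicity at least $e$ of $D|_V$ at $[1:0:\dots:0]$ imposes $h_V(e-1)<c$ conditions. So a general such $D$ avoids $\Sigma_c$. The curve
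\[
f=[\exp\exp\zeta:1:\exp\zeta:\dots:\exp\zeta^{m-1}]
\]
is Zariski dense in $V$. The equation of $D$ has degree at most $d-e$ in the first coordinate, so $N_f^{[k]}(r,D)\leqslant(d-e+o(1))\,T_f(r)$ for every $k$.
\end{rmk}

\begin{rmk}
We do not prove the Green--Griffiths conjecture for every smooth hypersurface, since the set $\Sigma$ of Corollary~\ref{GGcor} may contain smooth members. Nor do we reach the conjectural coefficient $d-n-1$ or the optimal degrees.
\end{rmk}

\subsection{Roadmap}
Suppose for simplicity that $f$ lies in $D=\{F=0\}$. The proof has three steps.

\smallskip\noindent\textbf{Step 1.}
We choose a maximal independent system $A=0$ of differential equations of degree much smaller than $d$ that are satisfied by $f$. It defines a variety $Z$ in a jet space. Maximality implies that no polynomial on $Z$ vanishes to high order along the jets of $f$.

\smallskip\noindent\textbf{Step 2.}
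The first $k$ derivatives of $F$ have large degree in only $n$ variables. If they cut $Z$ in large codimension along $f$, a dimension count produces a polynomial forbidden by Step 1. So the intersection has excess dimension. Along a suitable stratum of the space of pairs $(F,A)$ this excess persists, and every variation of $F$ has to be compensated by a variation of $A$.

\smallskip\noindent\textbf{Step 3.}
Along $f$, the variations of $A$ have small height, by the lemma on the logarithmic derivative. If $D\notin\Sigma_c$, the variations of $F$ include multiples of $(d-e)$-th powers of linear forms. A Wronskian shows that these cannot be compensated with small height.

\smallskip
Varying the equation is the method of Clemens \cite{Cl}, Voisin \cite{Vo} and Siu \cite{Siu}, although we construct no slanted vector fields. Step 1 is a relative form of the degree reduction of Bombieri and Esnault--Viehweg \cite{Bo,EV}. Our heights come from McQuillan's Nevanlinna classes \cite{Mc}. The Wronskian argument of Lemma~\ref{wronsk} is taken from \cite[\S2.1]{GHX1}, where it is applied to $(\ell_0+\tau\ell_1)^d$. We adapt it to derivatives and to linear systems of large codimension.

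\subsection{Structure of the article}
Section~\ref{prelim} sets up jets and heights. Sections~\ref{zero}, \ref{aux} and~\ref{trans} carry out the three steps. Section~\ref{proofs} proves Theorems~\ref{A} and~\ref{B}.

\section{\bf Preliminaries}\label{prelim}

\subsection{Parameters and Jets}
Fix integers $n\leqslant s<k$. Throughout, $C$ denotes constants depending only on $n$ and $k$, and $d$ is large. Put
\[
q=k-s,\qquad R=n+(n+1)k,\qquad \Lambda=\lceil\log d\rceil\geqslant2R^2,\qquad t_i=\lceil d^{\,n/(s+1)}\rceil\,\Lambda^{i+1}.
\]

Work in a standard affine chart of $\PP^n$ that meets $f(\C)$, with coordinates $x=(x_1,\dots,x_n)$. Regard $S_d$ as the space of polynomials of degree at most $d$ in $x$. Introduce one more variable $\lambda$, and give $\C^R$ the coordinates
\[
y=(x,z),\qquad z=(x',\dots,x^{(k)},\lambda,\lambda',\dots,\lambda^{(k-1)}).
\]
For $F\in S_d$, formal differentiation defines polynomials
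\[
\Phi^F_j=\big(F(x)'-\lambda F(x)\big)^{(j-1)}\in\C[y],\qquad1\leqslant j\leqslant k.
\]
They are linear in $F$, of degree at most $d$ in $x$, and of degree at most $k$ in $z$.

Let $D=\{F=0\}$. Substitute for $x$ the meromorphic coordinates $\bx$ of $f$. Substitute for $\lambda$ either $0$ or, if $f(\C)\not\subset D$, the function $F(\bx)'/F(\bx)$. This gives a tuple $\by=(\bx,\bz)$ of meromorphic functions. Let $Y\subset\C^R$ be the Zariski closure of its image, and put $K=\C(Y)=\C(\by)$.

\subsection{Heights}\label{heights}
We use the First Main Theorem and the lemma on the logarithmic derivative \cite{NW}. Choose radii $r_i\to\infty$ outside the exceptional sets of that lemma for $F(\bx)$, the entries of $\by$ and their first $k$ derivatives. Limits along $(r_i)$ are taken with respect to a nonprincipal ultrafilter. Put
\[
\mathsf n_j=\lim N_f^{[j]}(r_i,D)/T_f(r_i)\leqslant d,
\]
with $\mathsf n_j=0$ if $f(\C)\subset D$.

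Choose a smooth projective model $Y'$ of $K$ on which the tuples $[1:\bx]$, $[1:\bz]$ and, when it is nonzero, $[F(\bx):\dots:F(\bx)^{(k)}]$ define morphisms. The curve lifts to a Zariski dense entire curve $g$ in $Y'$. For a prime divisor $\Gamma\subset Y'$, set
\[
w_\Gamma=\lim T_g(r_i,\cO(\Gamma))/T_f(r_i),\qquad |u|_\Gamma=\exp(-\ord_\Gamma u)\quad(u\in K).
\]
Every element of $K$ has order function $O(T_f(r_i))$, so $w_\Gamma$ is finite. By the First Main Theorem, $w_\Gamma\geqslant0$. Write $\int\varphi=\sum_\Gamma w_\Gamma\varphi_\Gamma$. Principal divisors have bounded order function, which gives the product formula
\[
\int\log|u|=0\qquad(u\in K^*).
\]

For a nonzero tuple $u$ put $|u|=\max_i|u_i|$ and $\hgt(u)=\int\log|u|$. This height is nonnegative and invariant under scaling. If $u$ defines a morphism on $Y'$, then $\hgt(u)=\lim T_{[u]}(r_i)/T_f(r_i)$. The height of a subspace of $K^N$ is that of its Pl\"ucker vector, and the height of a polynomial is that of its coefficients. We need two properties.

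\begin{itemize}
\item[(H1)] Heights add under multiplication in $K[\tau]$. This is Gauss's lemma.
\item[(H2)] If $\psi$ is a linear map defined over $\C$, then $\hgt\psi(U)\leqslant\hgt U$ for every subspace $U$.
\end{itemize}
For (H2), choose $j$ constant linear forms that restrict to coordinates on $U\cap\ker\psi$. Together with $\psi$ they map $U$ isomorphically onto $\psi(U)\oplus K^j$. So the Pl\"ucker coordinates of $\psi(U)$ are constant linear combinations of those of $U$.

Put $\|u\|=\max(1,|u|)$ and $\mathsf h=\int\log(\|\bx\|\,\|\bz\|)$. A logarithmic derivative has only simple poles, and each further derivative raises pole orders by one. The lemma on the logarithmic derivative therefore gives
\begin{equation}\label{hy}
\int\log\|\bx\|=1,\qquad1\leqslant\mathsf h\leqslant C(1+\mathsf n_1),\qquad\mathsf h\leqslant C\ \text{ if }\lambda=0.
\end{equation}
Suppose that $f(\C)\not\subset D$, and let $j\leqslant k$. Then $F(\bx)^{(j)}/F(\bx)$ has poles of order at most $k$ over the hyperplane at infinity, and at most $\min\{k,\ord f^*D\}$ elsewhere. Hence
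\begin{equation}\label{hF}
0\leqslant\hgt\big(F(\bx),\dots,F(\bx)^{(k)}\big)\leqslant\mathsf n_k+k.
\end{equation}

\subsection{Multiplier Ideals}
Let $\cJ(X,\Delta)$ be the multiplier ideal of an effective $\mathbb Q$-divisor on a smooth variety. We use three results from \cite[\S\S9.4--9.5]{Laz}.

\begin{itemize}
\item[(M1)] On $\PP^R$, the sheaf $\cJ(\Delta)\otimes\cO(\lfloor\deg\Delta\rfloor)$ is globally generated. This follows from Nadel vanishing and Castelnuovo--Mumford regularity.
\item[(M2)] If $H\subset X$ is a smooth hypersurface not contained in the support of $\Delta$, and $0\leqslant\beta<1$ is rational, then $\cJ(H,\Delta|_H)\subset\cJ(X,\Delta+\beta H)\cdot\cO_H$.
\item[(M3)] $\cJ(\Delta_1+\Delta_2)\subset\cJ(\Delta_1)\,\cJ(\Delta_2)$.
\end{itemize}

\section{\bf Equations of Small Degree and a Zero Estimate}\label{zero}

Let $a(t)$ be the dimension of the $K$-span of the differentials $dQ(\by)$, where $Q\in I(Y)$ has degree at most $t$. It is nondecreasing and at most $R$. So for some $t\in\{t_0,\dots,t_R\}$,
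\begin{equation}\label{gap}
a(t)=a(\Lambda t)=:a.
\end{equation}
Choose $A=(A_1,\dots,A_a)$ in $I(Y)$, of degree at most $t$, with independent differentials at $\by$. Let $Z$ be the irreducible component of $\{A=0\}$ that contains $Y$. It is smooth of codimension $a$ at the generic point of $Y$. We number the coordinates $y_1,\dots,y_R$ so that
\[
J=\det(\partial A_i/\partial y_j)_{i,j\leqslant a}
\]
does not vanish at $\by$. For a polynomial $P$ that is nonzero on $Z$, let $\nu(P)$ be the order of $P|_Z$ at a general point of $Y$.

\begin{pro}\label{ZE}
If $P$ is nonzero on $Z$ and vanishes on $Y$, then
\[
\nu(P)<\frac{2R\deg P}{\Lambda t}.
\]
\end{pro}

\begin{proof}
Put $\nu=\nu(P)\geqslant1$. Taking closures of divisors in $\PP^R$, set
\[
\Delta=\Big(1-\frac1\nu\Big)\sum_{i=1}^a\dv A_i+\frac R\nu\dv P.
\]
Near a general point $o\in Y$, the variety $Y$ is defined by local coordinates $A_1,\dots,A_a,u_1,\dots,u_l$, with $a+l\leqslant R$. Consider the monomial valuation with weight $\nu$ on each $A_i$ and weight $1$ on each $u_j$. Its log discrepancy is $a\nu+l$. Its value on $\Delta$ is at least $a(\nu-1)+R\geqslant a\nu+l$. Hence every section of $\cJ(\Delta)$ vanishes on $Y$.

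Apply (M2) successively to $A_1,\dots,A_a$ near $o$. This shows that $\cJ(\Delta)\cdot\cO_Z$ contains $\cJ_Z=\cJ(Z,\frac R\nu\dv P|_Z)$. By (M3), $P^R\in\cJ_Z^{\,\nu}$. So $\cJ_Z$ contains an element of order at most $R$ at $o$. By (M1), there is a polynomial $Q$ with
\[
1\leqslant\nu(Q)\leqslant R,\qquad\deg Q\leqslant at+R\deg P/\nu.
\]

For $j>a$, the operator
\[
Q\longmapsto\frac{\partial(A_1,\dots,A_a,Q)}{\partial(y_1,\dots,y_a,y_j)}
\]
raises degrees by at most $at$. In the local coordinates $y_{a+1},\dots,y_R$ of $Z$, it acts as $J\,\partial/\partial y_j$. Applying at most $R-1$ of these operators, we obtain $Q_1$ with $\nu(Q_1)=1$ and $\deg Q_1\leqslant R^2t+R\deg P/\nu$.

Then $Q_1\in I(Y)$, and $dQ_1(\by)$ is independent of the $dA_i(\by)$. By \eqref{gap}, $\deg Q_1>\Lambda t$. Since $\Lambda\geqslant2R^2$, we get $R\deg P/\nu>\Lambda t/2$.
\end{proof}

\section{\bf Stratification and the Auxiliary Polynomial}\label{aux}

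This section does not involve the entire curve.

\subsection{Statement}
For $t\in\{t_0,\dots,t_R\}$ and $0\leqslant a\leqslant R$, let $\mathcal P_{t,a}$ be the vector space of pairs $b=(F,A)$, where $F\in S_d$ and $A$ is an $a$-tuple of polynomials of degree at most $t$ in $y$. Call a component $Z$ of $\{A=0\}$ \emph{regular} if $dA_1,\dots,dA_a$ are independent at its generic point.

Let $B\subset\mathcal P_{t,a}$ be a smooth subvariety through $b$. Consider the linear map
\begin{equation}\label{matrix}
T_bB\ni(\dot F,\dot A)\longmapsto\big(\dot A_1(y),\dots,\dot A_a(y),\ \Phi_1^{\dot F}(y),\dots,\Phi_k^{\dot F}(y)\big).
\end{equation}
In a basis of $T_bB$ it is a polynomial matrix with $a+k$ rows. Let $a'$ be the generic rank on $Z$ of its first $a$ rows. Let $\Theta$ be the tuple of its minors formed with $a'$ of the first $a$ rows and all of the last $k$ rows. We set $\Theta=0$ if there are no such minors.

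Compactify $\C^R$ as $\PP^n\times\PP^{R-n}$, with hyperplane classes $H_1$ and $H_2$. Put
\[
L=t(H_1+H_2),\qquad M=dH_1+kH_2.
\]
The entries of $\Phi=(\Phi_j^F)_j$ are sections of $M$, and those of $\Theta$ are sections of $kM+a'L$. For a nonarchimedean absolute value that is trivial on $\C$, and a tuple $Q$ of sections of $iH_1+jH_2$, write
\[
\nm Q=\frac{|Q(x,z)|}{\|x\|^i\|z\|^j}\leqslant1.
\]

\begin{pro}\label{AP}
The space $\mathcal P_{t,a}$ is a finite disjoint union of smooth irreducible locally closed strata $B$ such that, at every $b=(F,A)\in B$:
\begin{enumerate}
\item the projections of $T_bB$ and of $B$ to $S_d$ have the same dimension;
\item for every regular component $Z$ of $\{A=0\}$, there are an integer $\mu\geqslant1$ and a polynomial section $P$ of $\mu L$, nonzero on $Z$, such that
\begin{equation}\label{key}
\nm P\,\nm\Theta^\mu\leqslant\nm\Phi^{q\mu}
\end{equation}
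for every nonarchimedean absolute value of $\C(Z)$ that is trivial on $\C$.
\end{enumerate}
\end{pro}

By Noetherian induction, it suffices to show that every irreducible locally closed $B$ has a dense open subset with these properties. Property (1) follows from generic smoothness.

The locus in $\C^R\times B$ where $A=0$ and $d_yA$ has rank $a$ is smooth over $B$. We shrink $B$ and pass to a finite \'etale cover, which does not change tangent spaces. We may then assume that $TB$ is trivial, and that each component of this locus has nonempty irreducible fibres.

Fix one component, and let $\cZ$ be its closure in $\PP^n\times\PP^{R-n}\times B$. Its relative dimension is $p=R-a$. After shrinking $B$ again, the rank $a'$ is the same on $\cZ$ and on all its fibres. If $\Theta=0$ on $\cZ$, then \eqref{key} holds for any $P$. So we assume that $\Theta\neq0$.

\subsection{A Valuative Bertini Lemma}

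\begin{lem}\label{bertini}
The tuple $\Phi$ is nonzero on $\cZ$. Moreover, $\nm\Theta\leqslant\nm\Phi^q$ for every divisorial valuation of $\C(\cZ)$ whose centre dominates $B$ and has codimension at most $s$ in $\cZ$.
\end{lem}

\begin{proof}
Let $\theta=(\dot F,\dot A)$ be a vector tangent to $B$, with coefficients in $\C(\cZ)$, such that $\dot A(y)=0$. Then $(0,\theta)$ is tangent to $\cZ$. It defines a derivation of $\C(\cZ)$, again denoted by $\theta$, with
\begin{equation}\label{deriv}
\theta(y)=0,\qquad\theta(\Phi_j^F)=\Phi_j^{\dot F}(y).
\end{equation}
If $\Phi$ were zero, the matrix \eqref{matrix} would thus have rank $a'$, and $\Theta$ would be zero.

Let $\cO$ be the valuation ring, with uniformizer $\pi$, and let $l\leqslant s$ be the codimension of the centre. Note that $\C(B)\subset\cO$. Let $\mathcal T$ be the free $\cO$-module generated by a frame of $TB$. The kernel $\mathcal T_1\subset\mathcal T$ of the first $a$ rows of \eqref{matrix} is a direct summand of corank $a'$.

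Choose a transcendence basis $\beta$ of $\C(B)$. In a standard chart of $\PP^n\times\PP^{R-n}$ that meets the centre, choose coordinates $u_1,\dots,u_{p-l}$ that are algebraically independent over $\C(B)$ on the centre. Complete $(\beta,u)$ by elements $v_1,\dots,v_{l-1}\in\cO$ to a transcendence basis of the residue field. Then $d\beta,du,dv,d\pi$ is a basis of $\Omega_{\cO/\C}$.

Every $\theta\in\mathcal T_1$ satisfies $\theta(\beta)\in\cO$. It also satisfies $\theta(u)=0$, because the $u_i$ are rational functions of $y$. Put
\[
\mathcal T_2=\{\theta\in\mathcal T_1:\ \theta(v_1)=\dots=\theta(v_{l-1})=\theta(\pi)=0\}.
\]
This is a direct summand of $\mathcal T$ of corank at most $a'+s$. Its elements preserve $\cO$ and kill $\pi$, so $|\theta(g)|\leqslant|g|$ for all $g\in\C(\cZ)$. By \eqref{deriv}, $|\Phi_j^{\dot F}(y)|\leqslant|\Phi|$ for $\theta\in\mathcal T_2$.

Use a basis of $\mathcal T$ that extends a basis of $\mathcal T_2$; this does not change $\nm\Theta$. Normalize the rows of \eqref{matrix} as sections of $L$ or $M$. All entries then have size at most $1$, and those in the columns from $\mathcal T_2$ have size at most $\nm\Phi$. A minor of order $a'+k$ uses at least $k-s=q$ such columns.
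\end{proof}

\subsection{Proof of Proposition~\ref{AP}}
Choose a resolution of $\cZ$ on which the ideals $(\Phi)$, $(\Theta)$ and $(\Phi)^q+(\Theta)$ are invertible. Denote their divisors by $D_\Phi$, $D_\Theta$ and $D_0=\min(qD_\Phi,D_\Theta)$. Put
\[
E=qD_\Phi-D_0\geqslant0.
\]
By Lemma~\ref{bertini}, each component of $E$ that dominates $B$ has image of codimension greater than $s$ in $\cZ$. After shrinking $B$, every fibre $\widetilde Z$ is a resolution of the closure of the corresponding $Z$, all these divisors restrict to it, and the image of $E|_{\widetilde Z}$ has dimension at most $p-s-1$.

We now work on $\widetilde Z$. It suffices to find a polynomial section $P$ of $\mu L$, nonzero on $Z$, with $\dv P\geqslant\mu E$. Indeed, then $\dv P+\mu D_\Theta\geqslant q\mu D_\Phi$. This gives \eqref{key}, because every valuation has a centre on $\widetilde Z$. If $E=0$ there is nothing to prove.

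The line bundles
\[
M'=q(M-D_\Phi),\qquad M''=kM+a'L-D_0,\qquad G=M'+sM+a'L
\]
are globally generated, and $-E=G-M''$. For $0\leqslant j<\mu$ we have
\[
\mu L-jE=\mu(L+G)-(\mu-j)G-jM''.
\]
A general section of a globally generated bundle is a nonzerodivisor on the scheme $E$. Hence
\[
h^0(E,\mu L-jE)\leqslant h^0(E,\mu(L+G)).
\]
By asymptotic Riemann--Roch for nef bundles, vanishing on $\mu E$ therefore imposes at most
\[
\frac{(L+G)^{p-1}\cdot E}{(p-1)!}\,\mu^p+O(\mu^{p-1})
\]
linear conditions. The polynomial sections of $\mu L$ span a space of dimension $L^p\mu^p/p!+O(\mu^{p-1})$ on $Z$. So it is enough to show that $p\,(L+G)^{p-1}\cdot E<L^p$.

Expand $(L+G)^{p-1}\cdot E$ in the nef classes $L$, $M$ and $M'$. The terms containing $L^i$ with $i\geqslant p-s$ vanish, because of the dimension of the image of $E$. The classes $qM-E=M'+D_0$ and $qM-M'=qD_\Phi$ are effective. Thus every remaining term is at most $C\,L^i\cdot M^{p-i}$, with $p-i\geqslant s+1$. Finally $H_1^{n+1}=0$, and $L-tH_1$ and $L-tH_2$ are nef. Therefore
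\[
L^i\cdot M^{p-i}\leqslant C\,\frac{d^n}{t^{s+1}}\,L^p\leqslant\frac C\Lambda\,L^p.
\]
For large $d$, this proves the proposition.\qed

\subsection{The Sets $\Sigma_c$}\label{sigma}
Fix stratifications as in Proposition~\ref{AP} for the finitely many choices of chart, $t$ and $a$. Take the Zariski closures in $S_d$ of the projections of all strata. Let $\widehat\Sigma_c$ be the union of those closures that have codimension at least $c$, and put
\[
\Sigma_c=\{[F]\in\mathbf P_d:\ \C^*F\subset\widehat\Sigma_c\}.
\]
This set is closed, of codimension at least $c$.

If $D\notin\Sigma_c$, we choose its equation $F$ outside $\widehat\Sigma_c$. Then for every $A$, the stratum $B$ through $b=(F,A)$ satisfies
\begin{equation}\label{cod}
\codim\big(\text{image of }T_bB\text{ in }S_d\big)<c.
\end{equation}

\section{\bf Transversality Along the Entire Curve}\label{trans}

Two general hyperplane sections of $Y'$ under $[1:\bx]$ have no common component. So there are polynomials $\ell_0,\ell_1$ of degree at most one with $\hgt(\ell_0(\bx),\ell_1(\bx))=1$. Put $\tau_0=-\ell_0(\bx)/\ell_1(\bx)$. Then $\tau_0$ is nonconstant, and $\tau-\tau_0\in K[\tau]$ has height $1$.

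\begin{lem}[cf.~\cite{GHX1}]\label{wronsk}
Let $U\subset K[\tau]$ be a subspace of dimension $l$ that contains $j$ independent multiples of $(\tau-\tau_0)^w$. Then $\hgt U\geqslant j(w-l)$.
\end{lem}

\begin{proof}
We may assume that $w>l$. Complete the $j$ polynomials to a basis of $U$. The Wronskian of this basis with respect to $\tau$ is nonzero and divisible by $(\tau-\tau_0)^{j(w-l)}$. By (H1), its height is at least $j(w-l)$. Its coefficients are constant linear combinations of the Pl\"ucker coordinates of $U$, so its height is at most $\hgt U$.
\end{proof}

From now on, let $D\notin\Sigma_c$ have the equation $F$ chosen in \S\ref{sigma}, and let $h_V(e)\geqslant c$. Take $t$, $A$ and $Z$ from Section~\ref{zero}. Let $B$ be the stratum through $b=(F,A)$.

\begin{pro}\label{TR}
There is a constant $C_1=C_1(n,k)$ such that, if $d-e>C_1t\,\mathsf h$, then
\[
\Theta(\by)\neq0\qquad\text{and}\qquad\hgt\Theta(\by)\geqslant k(d-e-C_1).
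\]
\end{pro}

\begin{proof}
Evaluate the rows of \eqref{matrix} at $\by$, and regard them as elements of $(T_bB)^*\otimes K$. Let $U_0$ be the span of the first $a$ rows, and $U$ the span of all rows.

Some minor of order $a'$ of the first $a$ rows is nonzero on $Z$. Its degree is at most $Rt$, and $\Lambda\geqslant2R^2$. By Proposition~\ref{ZE}, it does not vanish on $Y$. Thus
\begin{equation}\label{U0}
\dim U_0=a',\qquad\hgt U_0\leqslant Rt\,\mathsf h.
\end{equation}

Let $W$ be a complement of $I(V)_e$ in $S_e$, so that $\dim W\geqslant c$. By \eqref{cod} and linear algebra over $\C(\tau)$, there is a nonzero $g_\tau\in W[\tau]$ such that
\[
G_\tau=(\ell_0+\tau\ell_1)^{d-e}g_\tau
\]
is the projection of some $\theta_\tau\in(T_bB)[\tau]$. Evaluation on $\theta_\tau$ is a linear map
\[
\psi\colon(T_bB)^*\otimes K\longrightarrow K[\tau]
\]
defined over $\C$.

Since $f$ is Zariski dense in $V$, the polynomial $\varphi=G_\tau(\bx)\in K[\tau]$ is nonzero. Its order $w$ at $\tau_0$ is at least $d-e>k$. The map $\psi$ sends the last $k$ rows to
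\[
\varphi_j=(\varphi'-\lambda\varphi)^{(j-1)},\qquad1\leqslant j\leqslant k.
\]
Here the derivatives are taken coefficientwise, with respect to the variable of the entire curve. Since $\tau_0'\neq0$, the order of $\varphi_j$ at $\tau_0$ is exactly $w-j$. So the $\varphi_j$ are independent multiples of $(\tau-\tau_0)^{d-e-k}$.

Suppose that a nontrivial combination of the last $k$ rows lies in $U_0$. Then (H2) and Lemma~\ref{wronsk} give $\hgt U_0\geqslant d-e-k-R$. For large $C_1$, this contradicts \eqref{U0}.

Hence $\dim U=a'+k$, and a Pl\"ucker vector of $U$ occurs among the entries of $\Theta(\by)$. Applying (H2) and Lemma~\ref{wronsk} once more, we get
\[
\hgt\Theta(\by)\geqslant\hgt U\geqslant\hgt\psi(U)\geqslant k(d-e-2k-R).\qedhere
\]
\end{proof}

\section{\bf Proofs of the Second Main Theorems}\label{proofs}

In both proofs, $P$ and $\mu$ are given by Proposition~\ref{AP} for the regular component $Z$. Since $\deg P\leqslant2\mu t$, Proposition~\ref{ZE} gives
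\begin{equation}\label{nu}
\nu:=\nu(P)<4R\mu/\Lambda\leqslant\mu.
\end{equation}

\subsection{Proof of Theorem~\ref{A}}
Take $k>n/\eta$ and $s=k-1$. Then $q=1$ and $t=o(d^\eta)$.

Suppose that the conclusion fails. If $f(\C)\subset D$, take $\lambda=0$. Otherwise take $\lambda=F(\bx)'/F(\bx)$, and choose the radii of \S\ref{heights} in the set of infinite length where the inequality fails. In both cases
\[
\Phi(\by)=0,\qquad\mathsf n_1\leqslant(d-e)\,d^{-\eta}.
\]
Since $(d-e)\,d^{-\eta}\geqslant1$, \eqref{hy} gives $\mathsf h\leqslant C(d-e)\,d^{-\eta}$. Hence $C_1t\,\mathsf h<d-e$ for large $d$, and Proposition~\ref{TR} shows that $\Theta(\by)\neq0$.

If $Y=Z$, then \eqref{key} fails for the trivial absolute value. So $Y\neq Z$. Apply \eqref{key} to the absolute value of $\C(Z)$ given by the order of vanishing along $Y$. The tuple $\Phi$ vanishes on $Y$, and $\Theta$ does not. Therefore $\nu\geqslant\mu$, which contradicts \eqref{nu}.\qed

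\subsection{Proof of Theorem~\ref{B}}
Take $s=n$ and $\lambda=0$. Then $q=k-n$, $t=o(d)$ and $\mathsf h\leqslant C$. Suppose that the conclusion fails. We can then choose the radii so that
\begin{equation}\label{fail}
0\leqslant\mathsf n_k\leqslant d-\frac kq\,e-\varepsilon d.
\end{equation}
In particular $d-e\geqslant\varepsilon d$, so Proposition~\ref{TR} applies. At each prime divisor $\Gamma$ of $Y'$, put
\[
\rho=\frac{\max_{0\leqslant j\leqslant k}|F(\bx)^{(j)}|}{\|\bx\|^d\|\bz\|^k},\qquad\sigma=\nm{\Theta(\by)}.
\]
Both numbers lie in $(0,1]$, and $\nm{\Phi(\by)}\leqslant\rho$. By \eqref{hF} and Proposition~\ref{TR},
\begin{equation}\label{ints}
d-\mathsf n_k-k\leqslant\int\log\frac1\rho\leqslant d+C,\qquad\int\log\frac1\sigma\leqslant ke+Ct.
\end{equation}

The curve no longer satisfies $\Phi=0$, so we estimate the leading Taylor coefficient of $P$ at $\by$. Write $u=(u_1,u_2)$ for the increments of the first $a$ and the last $R-a$ coordinates. Solving $A(\by+u)=0$ for $u_1$ gives a formal parametrization $y(u_2)$ of $Z$ at $\by$, with coefficients in $K$. The series $P(y(u_2))$ has order $\nu$. Let $p_0\in K^*$ be one of its nonzero coefficients of degree $\nu$.

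Fix $\Gamma$, with valuation ring $\cO$, and choose $\gamma\in K$ with $|\gamma|=(\|\bx\|\|\bz\|)^t$. The polynomials $A_i(\by+u)/\gamma$ have coefficients in $\cO$ and no constant term. Their Jacobian matrix $\mathbf J$ in $u_1$ at $0$ has determinant $\delta=J(\by)/\gamma^a\in\cO$. Substitute $u_1=\delta v_1$ and $u_2=\delta^2v_2$, and multiply by $\delta^{-2}\operatorname{adj}\mathbf J$. The system becomes
\[
v_1+\Psi(v_1,v_2)=0,
\]
where $\Psi$ has coefficients in $\cO$, no constant term, and $\partial\Psi/\partial v_1(0)=0$. So $v_1$ is a power series in $v_2$ with coefficients in $\cO$ and no constant term.

Choose $\kappa\in K$ with $|\kappa|=\rho\,|\delta|^2$. Then all coefficients of $y(\kappa v)-\by$ have absolute value at most $\rho$. The substitution $y=y(\kappa v)$ embeds $\C[Z]$ in $K\otimes_\cO\cO[[v]]$. The Gauss norm of this ring, the maximum of the absolute values of the coefficients, thus defines an absolute value on $\C(Z)$. For this absolute value,
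\[
\|x\|=\|\bx\|,\qquad\|z\|=\|\bz\|,\qquad\nm\Phi\leqslant\rho,\qquad\nm\Theta\geqslant\sigma.
\]
The third relation follows from Taylor's formula, and the fourth from looking at constant terms. Now \eqref{key} gives
\[
|p_0|\,\big(\rho\,|\delta|^2\big)^\nu\leqslant\big(\|\bx\|\|\bz\|\big)^{\mu t}\,\big(\rho^q/\sigma\big)^\mu.
\]

Take logarithms and sum over $\Gamma$. By the product formula, $\int\log|p_0|=0$ and $\int\log(1/|\delta|)=at\,\mathsf h$. Using \eqref{nu} and \eqref{ints}, we obtain
\[
q\,(d-\mathsf n_k-k)\leqslant ke+Ct+\frac\nu\mu\,(d+Ct)\leqslant ke+Ct+\frac{Cd}{\Lambda}.
\]
The last two terms are $o(d)$, uniformly in $D$, $f$, $c$ and $e$. For large $d$ this contradicts \eqref{fail}.\qed

\end{document}
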